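# Asymptotics of the correlation energy of heavy atoms up to order $Z$

Claude

*Autonomous unpublished manuscript*

## 1. Problem

We study the neutral atom with nuclear charge $Z\in\mathbb N$, that is, the operator
$$\mathsf H=\sum_{1\le j\le Z}\Bigl(-\Delta_{x_j}-\frac Z{|x_j|}\Bigr)+\sum_{j<k}|x_j-x_k|^{-1}\quad\text{on }\bigwedge\nolimits^Z L^2(\mathbb R^3,\mathbb C^2).\tag{1.1}$$
The energy unit is two hartrees. Let $\mathsf E$ be the ground state energy. Let $\mathsf E^{\rm HF}$ be the minimum over all Slater determinants, with no symmetry imposed. The difference $\mathsf E-\mathsf E^{\rm HF}$ is the *correlation energy*.

The formal expansion [KR] and the numerical work [BCGP] led to the conjecture that it behaves like $-AZ\log Z+BZ$. The electron gas predicts $A$, but not $B$. The value of $B$ has been estimated by extrapolation, at about 37 millihartrees, and even its existence was open. We prove the conjecture and identify $B$.

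Put $h=Z^{-1/3}$. The Thomas–Fermi potential and density are $W(x)=Z^{4/3}w(x/h)$ and $\rho^{\rm TF}=W^{3/2}/3\pi^2$. Equip the surface $\Sigma=\{|\xi|^2=w(x)\}$ with the measure $d\Sigma=2(2\pi)^{-3}\delta(|\xi|^2-w)\,dx\,d\xi$. Let $\mathcal L$ be the self-adjoint generator in $L^2(\Sigma)$ of the Hamiltonian flow of $|\xi|^2-w$. On $\dot H^1(\mathbb R^3)$, with squared norm $\|\nabla f\|^2/4\pi$, define $\chi^{\rm cl}_\sigma$ by the quadratic form
$$\langle f,\chi^{\rm cl}_\sigma f\rangle=\bigl\langle f,\mathcal L^2(\mathcal L^2+\sigma^2)^{-1}f\bigr\rangle_{L^2(\Sigma)},\qquad\sigma>0.\tag{1.2}$$
Further, let
$$\mathcal J(\chi)=\frac1{2\pi}\operatorname{Tr}\bigl(\log(1+\chi)-\chi\bigr),\qquad \mathsf j(u)=\frac32\int_{\mathbb R^3}\frac{\mathsf L(q,u)^2}{|q|^4}\,dq,\tag{1.3}$$
where $\mathsf L$ is the Lindhard function,
$$\mathsf L(q,u)=\frac4{(2\pi)^3}\int_{|\xi|<1<|\xi+q|}\frac{\omega\,d\xi}{\omega^2+u^2},\qquad\omega=|\xi+q|^2-|\xi|^2.$$
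Finally, let
$$\kappa=\frac{1-\log2}{\pi^2},\qquad\kappa_{\rm x}=\frac{\log2}{12}-\frac{3\zeta(3)}{8\pi^2}.$$

**Theorem 1.1.** *As $Z\to\infty$,*
$$\mathsf E=\mathsf E^{\rm HF}-\frac\kappa3Z\log Z+\mathsf bZ+o(Z),\tag{1.4}$$
*where*
$$\begin{aligned}\mathsf b={}&\int_0^\infty\Bigl(\mathcal J(\chi^{\rm cl}_\sigma)+\frac\kappa\sigma1_{\sigma>1}\Bigr)d\sigma-\int_0^\infty\Bigl(\mathsf j(u)-\frac\kappa u1_{u<1}\Bigr)du\\&-\frac\kappa{3\pi^2}\int w^{3/2}\log w\,dx+\kappa_{\rm x}.\end{aligned}\tag{1.5}$$
*The operators $\chi^{\rm cl}_\sigma$ are Hilbert–Schmidt, and all the integrals converge absolutely.*

Thus shell structure causes no oscillation at order $Z$. The first term in (1.5) is nonlocal: it depends on whole classical orbits.

**Corollary 1.2.** *The kinetic energy of any ground state exceeds that of any Hartree–Fock minimizer by $\frac\kappa3Z\log Z-\mathsf bZ+o(Z)$.*

**Remark 1.3.** (i) The best published estimate I know is $\mathsf E-\mathsf E^{\rm HF}=O(Z^{5/3-c})$ [FS1, Ba, GS]. For the homogeneous gas, the analogue of (1.4) is the formula of Gell-Mann and Brueckner [GB], which Sawada [Sa] explained by treating particle–hole pairs as bosons. Rigorous versions on the torus in the mean-field regime are in [HPR, BNPSS, CHN]. An upper bound in the thermodynamic limit is in [BLPS].

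(ii) We follow the scheme of Ivrii [I1]. One completes the square in the Coulomb energy around a mean-field density, pays for the indirect part with kinetic energy, and reduces the problem to one-particle trace asymptotics. Here the square is completed as an operator, around the Hartree–Fock state, and it is kept rather than dropped. Lemma 3.1 replaces the Lieb–Oxford inequality, in the spirit of [Ba, GS].

Besides textbook WKB theory and semiclassical calculus, we use the following results.

**(A)** [L] We have $W\asymp\min(Z/|x|,|x|^{-4})$, and each derivative costs a factor $|x|^{-1}$. Both $|x|w$ at $0$ and $|x|^4w$ at infinity have positive limits. Away from $0$, $\Delta w=\frac4{3\pi}w^{3/2}$.

**(B)** [So, Theorem 1.4 and Section 3] A Hartree–Fock minimizer $P$ exists. Let $\rho$ be its density, let $\varphi=Z/|x|-\rho*|x|^{-1}$, and let $\mathsf X$ have kernel $P(x,y)/|x-y|$. Then $P$ projects onto the $Z$ lowest eigenvectors of $-\Delta-\varphi-\mathsf X$. The largest of their eigenvalues is some $\mu\le0$. Moreover, $|\varphi-W|\le C|x|^{-4+c}+C$.

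**(C)** [I2, Section 1.4] Let $\rho_\Psi$ be the density of a ground state. The Coulomb self-energy of $\rho_\Psi-\rho^{\rm TF}$ is $O(Z^{5/3-c})$.

**(D)** [FS2] The action $\mathcal F(\Lambda)=\int_0^\infty(w(r)-\Lambda^2/r^2)_+^{1/2}dr$ satisfies $\mathcal F''\le-c<0$ wherever $\Lambda>0$ and $\mathcal F>0$. In particular, the periodic points have measure zero in $\Sigma$.

**(E)** [LS, Theorem A.1] Let $\Psi=\sum\Psi_j$ be an orthogonal decomposition of a unit vector, and let a form $H$ couple only indices at distance at most $4$. Put $d_k=\sum_j\langle\Psi_j,H\Psi_{j+k}\rangle$. For every $n$, some normalized combination of at most $n$ consecutive $\Psi_j$ has energy at most $\langle\Psi,H\Psi\rangle+Cn^{-2}\sum_{k=1}^4|d_k|$.

**(F)** [OMS] The second-order exchange energy of the homogeneous electron gas is $\kappa_{\rm x}$ per electron.

Section 2 "One-particle estimates" prepares the ground. Sections 3 "Lower estimate" and 4 "Upper estimate" reduce the correlation energy to a one-particle expression, which is computed in Section 5 "Trace asymptotics". Section 6 "Miscellaneous" contains the proof of Corollary 1.2 and some questions. For operators, $\|\cdot\|_q$ denotes a Schatten norm.

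## 2. One-particle estimates

Let
$$V=\varphi+\mu,\quad F=-\Delta-V-\mathsf X,\quad Q=1-P,\quad\Pi_E=1(|F|\le E),$$
and let $e(x,E)$ be the density of $\Pi_E$. For a length $\ell\in[1/Z,1]$ put
$$p=\min\bigl((Z/\ell)^{1/2},\ell^{-2}\bigr),\quad\nu=p\max(1,h/\ell)^{1/2},\quad\delta_\ell=\min(Z,\ell^{-3}),\quad\varsigma=\min(\ell/h,h/\ell).$$
At a point $x$ we take $\ell=|x|$, truncated to this interval. We have $p\ell\ge1$, $\delta_\ell\le p/\ell$ and
$$\nu\ell^2=\min(1,\ell/h),\quad\nu^2\ell^3\le Z^{1/3},\quad\nu^2p\ell^3\le Z\varsigma^{1/2},\quad\nu\delta_\ell\ell^2\le Z\varsigma.\tag{2.1}$$

Fix a nonzero radial $f_0\in C_0^\infty(B(0,\frac14))$ with $0\le f_0\le1$, and write $f(x)=f_0((x-z)/r)$. As in [FL], scaling gives
$$|x-y|^{-1}=\int f(x)f(y)\,d\mathsf m,\qquad d\mathsf m=c_0r^{-5}dz\,dr.\tag{2.2}$$

**Proposition 2.1.** *We have $|\mu|\le C$, $\rho\le Cp^3$, $\|\mathsf X\|\le CZ$, and*
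$$\|1_{B(x,\ell/8)}\mathsf X\|\le Cp,\qquad\int\frac{|P(x,y)|^2}{|x-y|^k}dy\le Cp^{3+k}\quad(k=1,2).\tag{2.3}$$
*For $h\le R\le1$ we have $\int_{|x|>R}\rho\le CR^{-3}$. For $|x|\ge1/2Z$ we have $|V|+\ell|\nabla V|\le Cp^2$, and $V\ge cp^2$ if also $|x|\le c$.*

*Proof.* The Lieb–Thirring inequality gives $\int\rho^{5/3}\le CZ^{7/3}$. Hence $0\le\mathsf X\le\rho*|x|^{-1}\le CZ^{4/3}$, so $\|\Delta P\|\le CZ^2$ and $\rho\le CZ^3$. Together with (A) and (B), this gives $|\varphi|\le Cp^2$ for $|x|\ge1/2Z$, and $\varphi\ge cp^2$ if also $|x|\le c$.

Split $\mathsf X=\int fPf\,d\mathsf m$ at a radius $r\le\ell/8$. The Schur test with weight $\rho^{1/2}$, applied to the small radii, gives
$$\|1_{B(x,\ell/8)}\mathsf X\|\le\frac Cr+C\sup_{y\in B(x,\ell/4)}\int_{|y'-y|<r}\frac{\rho(y')\,dy'}{|y-y'|}.\tag{2.4}$$
Let $|x|\ge1/Z$. Testing $\Delta\varphi=4\pi\rho$ against a cut-off Coulomb kernel bounds (2.4) by $Cp^2$ when $r=\ell/8$.

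Let $Y_E$ be the Green function of $-\Delta+E$ with pole $x$, cut off smoothly to $B(x,\ell/8)$. Write $(-\Delta+E)Y_E=\delta_x+R_E$. An occupied orbital with eigenvalue $\varepsilon_i$ satisfies
$$u_i(x)=\langle Y'_{p^2-\varepsilon_i},u_i\rangle,\qquad Y'_E=(p^2+\varphi+\mathsf X)Y_E-R_E.$$
For $E\ge p^2$ we have $\|\partial_EY'_E\|\le Cp^2E^{-5/4}$. Integrating from $E=\infty$ and using the Minkowski and Bessel inequalities, we get
$$\rho(x)\le Cp^4(p^2+|\mu|)^{-1/2}.$$

Testing $\Delta(\varphi-W)=4\pi(\rho-\rho^{\rm TF})$ and using (B) shows that a small fixed shell carries mass at least $c$. Hence $|\mu|\le C$. Splitting at the radius $1/8p$ now gives (2.3), and splitting at $1/Z$ gives $\|\mathsf X\|\le CZ$. The gradient bound is the interior estimate for Poisson's equation. The exterior mass is bounded by testing that equation against a cutoff of the ball and using neutrality. ∎

**Proposition 2.2.** *The following hold.*

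1. *$e(x,E)\le C(pE+E^{3/2})$ for $E\ge p/\ell$.*
2. *$e(x,E)\le C\nu E$ for $\delta_\ell\le E\le p^2$.*
3. *$\|1_{B(x,r)}\Pi_{\delta_\ell}\|^2\le Cr/\ell$ for $|x|\le c$.*
4. *$-\Delta\le CZ^{1/3}(Z+|F|)$.*

*Proof.* We use Morawetz multipliers, as in [PV]. With $G=(-\Delta-V)u$,
$$\operatorname{Re}\langle G,2\nabla\phi\cdot\nabla u+u\Delta\phi\rangle=\int\Bigl(2\nabla\bar u\cdot\phi''\nabla u-\tfrac12|u|^2\Delta^2\phi+|u|^2\nabla\phi\cdot\nabla V\Bigr).\tag{2.5}$$
The weight $\phi=(r^2+|y-x|^2)^{1/2}$ has $\phi''\ge r^2\phi^{-3}$ and $-\Delta^2\phi=15r^4\phi^{-7}$.

Let $|x|\ge1/Z$, and first let $u$ be supported in $B(x,\ell/8)$. By (2.5) and Hardy's inequality,
$$r^{-1}\int_{B(x,2r)}(|\nabla u|^2+r^{-2}|u|^2)\le C\|G\|\|\nabla u\|+Cp^2\ell^{-1}\|u\|^2.$$
Letting $r\to0$ bounds $|u(x)|^2$. If $V\ge cp^2$, pairing the equation with $u$ times a cutoff of $B(x,2r)$ bounds $p^2r^{-1}\|u\|^2_{B(x,r)}$ in the same way.

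For general $u$, insert a cutoff and use the Caccioppoli inequality. For $1/8p\le R\le\ell/8$ and $r\le R$ we obtain
$$|u(x)|^2+p^2r^{-1}\|u\|_{B(x,r)}^2\le Cp^2R^{-1}\|u\|^2_{B(x,R)}+CR\|G\|^2_{B(x,R)}.\tag{2.6}$$
The second term on the left is omitted if $|x|>c$.

For a unit vector $u\in\operatorname{Ran}\Pi_E$ we have $\|G\|_{B(x,R)}\le E+Cp$. Taking $R=p/8E$ proves 1 and 3 at these points. If $E>p^2$, replace $p$ by $E^{1/2}$.

Next let $Z\le E\le Z^2$ and $R=Z^{1/3}E^{-2/3}\le h$. Use (2.5) with $\phi=R(R^2+|x|^2)^{1/2}$. Then $\nabla\phi=ax$ and $\phi''\ge a^3$, where $a=(1+|x|^2/R^2)^{-1/2}$. The density bound gives $a|x||\nabla(\rho*|x|^{-1})|\le CZ^{3/2}R^{1/2}\le CZ/R$. Subtract twice the real part of the equation paired with $a^3u$. Since $(1-a^3)/|x|\le C/R$, we get
$$\langle u,Z|x|^{-1}u\rangle\le CRE\|\nabla u\|+CZ/R.$$
Also $\|\nabla u\|^2\le\langle u,Z|x|^{-1}u\rangle+CE$. Therefore
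$$\|\nabla u\|^2+\langle u,Z|x|^{-1}u\rangle\le C(ZE)^{2/3}\le CZ^{1/3}E.\tag{2.7}$$
Inserting this in (2.6), with radius $\ell/8$, gives 2 for $E\le p/\ell$.

For $|x|\le1/Z$, statements 1–3 follow from (2.7) and $\|u\|_\infty^2\le C\|\nabla u\|\|\Delta u\|$. Finally, sum the first bound of (2.7) over dyadic $E$ by Cauchy–Schwarz, and use $-\Delta\le2F+CZ^2$ for $|F|>Z^2$. This gives 4. ∎

**Proposition 2.3.** *Let $\psi$ be smooth and compactly supported where $\ell(x)\asymp\ell$. For $r\le\ell$,*
$$\|Q\psi P\|_2^2\le Cp^2\bigl(r^{-1}\|\psi\|^2+r\|\nabla\psi\|^2\bigr).\tag{2.8}$$

*Proof.* We may take $\psi$ real. For $r\le1/p$ use $\rho\le Cp^3$. Otherwise decompose $Q\psi P$ according to the energy transfer $\omega\ge0$.

The part $\omega\le p/r$ contributes at most $\|\psi\Pi_{p/r}\|_2^2\le Cp^2r^{-1}\|\psi\|^2$.

For $p/r\le E\le p^2$, the part $\omega\asymp E$ contributes at most
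$$CE^{-2}\|\Pi_E[F,\psi]\Pi_E\|_2^2\le Cp^3E^{-1}(\|\nabla\psi\|^2+\|\psi\|^2).$$
Indeed, $\nabla\Pi_E$ and $\mathsf X$, restricted to the support of $\psi$, have norm at most $Cp$.

The part $\omega\ge p^2$ is controlled by (2.3) and the sum rule for the first moment of $\omega$:
$$\operatorname{Tr}P\psi[F,\psi]=\int\rho|\nabla\psi|^2+\frac12\iint\frac{|P(x,y)|^2(\psi(x)-\psi(y))^2}{|x-y|}\le Cp^3\|\nabla\psi\|^2+Cp^4\|\psi\|^2.\tag{2.9}$$
Summing the three parts proves (2.8). ∎

To each $f$ in (2.2) assign $\ell=\max(|z|,r)$, truncated as before. Set
$$\mathcal A_1=\{r<\min(p^{-7/4},Z^{-1/5})\},\qquad\mathcal A_2=\{r\ge Z^{-1/5}\}.$$
On the remaining set $p\ge Z^{4/35}$. Divide it into $O(\log^2Z)$ *cells* on which $\ell$ and $r$ vary by a factor of at most two, separating $|z|<r$ from $|z|\ge r$. A cell is *wide* if $|z|<r$ and $r>h$, and *regular* otherwise. A cell has measure at most $C\ell^3r^{-4}$, and on it $\int f(x)\,d\mathsf m\le C/r$.

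Put $E_r=\min(p/r,p^2)$. On a regular cell, for $\delta_\ell\le E\le p^2$,
$$\begin{gathered}\operatorname{Tr}fP\le Cp^3r^3,\qquad\operatorname{Tr}f\Pi_E\le C\nu Er^3,\\ \|\Pi_{\delta_\ell}f\Pi_{\delta_\ell}\|\le Cr/\ell,\qquad\|QfP\|_2^2\le Cpr^3E_r.\end{gathered}\tag{2.10}$$
This is immediate if $\ell(x)\asymp\ell$ on the support of $f$. Otherwise $r\asymp\ell$, and we decompose $f$ dyadically about the nucleus. The same decomposition gives
$$\operatorname{Tr}f\Pi_{\delta_\ell}+\|QfP\|_2^2\le CZ^{2/3}\ \text{ on wide cells},\qquad\int_{\mathcal A_2}\|QfP\|_2^2\,d\mathsf m\le CZ^{19/20}.\tag{2.11}$$
For the last bound, stop the decomposition at $|x|=Z^{-1/4}$. The mass outside that ball is $O(Z^{3/4})$.

## 3. Lower estimate

### 3.1. Completing the square

Let $\Omega$ be the Hartree–Fock determinant, regarded as the vacuum for particles and holes. Write $\hat T=d\Gamma(T)-\operatorname{Tr}TP$. Then $K=\hat F\ge0$ is the sum of $|F|$ over particles and holes. Wick's theorem gives
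$$\mathsf H-\mathsf E^{\rm HF}=K+\tfrac12\int{:}\hat f^2{:}\,d\mathsf m.\tag{3.1}$$
Let $\mathcal Q_{\mathcal A}$ be the part of the last term coming from a set $\mathcal A$.

Fix a state $\Psi$ with one-particle density matrix $\gamma$. We also write $K$ for its expectation. For a *window* $\Pi=\Pi_\delta$ put $P_\pm=1(\pm F>\delta)$, and let $\mathcal N$ count the particles and holes outside the window. A singular value decomposition of $T$ gives the first two of the following bounds, and a commutator gives the third:
$$\begin{gathered}\|\widehat{TT'P_+}\Psi\|\le\|T\|_2\|T'P_+\gamma^{1/2}\|_2,\qquad\|\widehat{P_-T'T}\Psi\|\le\|T\|_2\|(1-\gamma)^{1/2}P_-T'\|_2,\\ \|\hat T^*\Psi\|^2\le\|\hat T\Psi\|^2+\|T\|_2^2.\end{gathered}\tag{3.2}$$
In particular, $\|\hat T\Psi\|\le C\|T\|_2\|(\mathcal N+1)^{1/2}\Psi\|$ whenever $\Pi T\Pi=0$.

Let $b=P_-fP_++P_-f\Pi+\Pi fP_+$. Let $\beta$ be the sum of $\|\hat T\Psi\|$ over these three blocks $T$. Put
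$$n=\operatorname{Tr}f\bigl(P_+\gamma P_++P_-(1-\gamma)P_-\bigr),\quad\mathsf v^2=\|QfP\|_2^2+\operatorname{Tr}f\Pi,\quad\varpi^2=\|\Pi f\Pi\|\operatorname{Tr}f\Pi.$$
Define $n_0$ like $n$, with $Q,P$ in place of $P_+,P_-$. Then $n_0\le2n+2\operatorname{Tr}f\Pi$.

**Lemma 3.1.** *We have*
$$\langle{:}\hat f^2{:}\rangle\ge\|\hat f\Psi\|^2-C(\|QfP\|_2^2+n_0),\tag{3.3}$$
$$\langle{:}\hat f^2{:}\rangle\ge2\operatorname{Re}\langle\hat b^2\rangle-2\beta^2-C(\varpi^2+n),\tag{3.4}$$
$$\langle{:}\hat f^2{:}\rangle\ge-C(\beta\mathsf v+\varpi^2+n).\tag{3.5}$$
*On any cell, $\int n\,d\mathsf m\le CK/r\delta$. On a regular cell with $1\le\delta\le p^2$,*
$$\int\beta^2d\mathsf m\le C\nu r^2(1+\delta_\ell/\delta)K\log Z.\tag{3.6}$$
*For the block $P_-fP_+$ alone, the restriction $\delta\le p^2$ is unnecessary.*

*Proof.* Let $\tilde\gamma=\gamma-P$. The symmetric bilinear form $\langle{:}\hat T\hat T'{:}\rangle$ equals $\langle\hat T\hat T'\rangle-c(T,T')$, where
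$$c(T,T')=\operatorname{Tr}(TQT'-T'PT)\tilde\gamma+\operatorname{Tr}PTQT'.$$
Put $J=Q-P$. To get (3.3), write $fJf=f^2J+f[J,f]$ and use $\tilde\gamma^2\le Q\gamma Q+P(1-\gamma)P$.

Next write $f=b+b^*+a$, so that $a$ is block diagonal. Then
$$\begin{aligned}\langle{:}\hat f^2{:}\rangle={}&\|(\hat a+2\hat b)\Psi\|^2-2\|\hat b\Psi\|^2+2\operatorname{Re}\langle\hat b^2\rangle\\&-c(a,a)-4\operatorname{Re}c(a,b)-2c(b^*,b)-2\operatorname{Re}c(b,b).\end{aligned}$$
Here $Qb=Q\Pi fP_+$, $bP=P_-f\Pi P$ and $\|f^{1/2}P_\pm\tilde\gamma\|_2^2\le n$. Hence
$$|c(a,a)|\le C(\varpi^2+n),\qquad|c(b^*,b)|\le n,\qquad|c(a,b)|\le C\varpi n^{1/2},$$
$$|c(b,b)|=|\operatorname{Tr}P_-f\Pi JfP_+\tilde\gamma|\le\|f\Pi\|_2\|\Pi f^{1/2}\|n^{1/2}\le\varpi n^{1/2}.$$
This proves (3.4). By (3.2), $|\langle\hat b^2\rangle|\le C\beta(\beta+\mathsf v)$. So (3.5) follows from (3.4) if $\beta\le\mathsf v$, and from (3.3) otherwise.

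The bound on $\int n$ follows from $\mathcal N\le K/\delta$. For (3.6), split $P_\pm$ into layers $P_j^\pm$ with $|F|\asymp E_j=2^j\delta$, merging all layers above $p^2$ into one. Assign each block of $b$ to its higher layer, and to the particle layer in case of a tie.

This gives $O(\log Z)$ terms $RfP_j^+$ and $P_j^-fR$. In each of them, either $R\le\Pi_{E_j}$, or $j$ is the last layer and $R\le P_-+\Pi$. In both cases (2.10) gives $\operatorname{Tr}fR\le C\nu r^3(E_j+\delta_\ell)$. Apply (3.2) with $T'=f^{1/2}$. The square of the second factor integrates to at most $CK_j/rE_j$, where $K_j$ is the energy in the layer. Summing by Cauchy–Schwarz gives (3.6). ∎

Fix parameters $L_j=Z^{\epsilon_j}$ with $0<\epsilon_0\ll\epsilon_1\ll\epsilon_2\ll\epsilon_3\ll1$. Powers of $\log Z$ will be absorbed into $L_0$. An error is *negligible* if it is $O(Z^{-c}(K+Z))$ for some $c>0$. The main region is the following set, taken to be a union of cells:
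$$\mathcal G=\{\varsigma\ge1/L_0,\ r\ge Z^{-5/6}\}.$$

**Proposition 3.2.** *For every measurable $\mathcal A$,*
$$\mathcal Q_{\mathcal A}\ge-\tfrac12K-Z\log^CZ.\tag{3.7}$$
*Moreover, $\mathcal Q_{\mathcal G^c}$ has a negligible lower bound.*

*Proof.* On a subset of $\mathcal A_1$, undo the normal ordering. The pair interaction is nonnegative. Its direct and exchange potentials have norm at most $C\sup\min(p^{-1/2},p^3Z^{-2/5})\le CZ^{-2/35}$. So this set costs $O(Z^{33/35})$.

The total number of particles and holes is
$$2\operatorname{Tr}P(1-\gamma)\le2\operatorname{Tr}P\Pi_Z+2K/Z\le CZ^{3/4}+2K/Z.\tag{3.8}$$
Here we used Proposition 2.2 for $|x|\le Z^{-1/4}$, and the exterior mass bound elsewhere. By (3.3) and (2.11), the set $\mathcal A_2$ is negligible.

On a cell take $\delta=\max(\delta_\ell,p^{1/8}/r)\le CE_r$. Then $\int n$ is negligible. A wide cell costs a further $CZ\varsigma$, by (3.3) and (2.11). On a regular cell, (2.1), (2.10) and (3.6) give
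$$\int\beta\mathsf v\,d\mathsf m\le C\bigl(Z\varsigma^{1/2}\min(1,pr)K\log Z\bigr)^{1/2}.$$
If $\delta=\delta_\ell$, then $\int\varpi^2\le C\nu\delta_\ell\ell^2\le CZ\varsigma$. In all cases $\varpi\le\operatorname{Tr}f\Pi$, so $\int\varpi^2\le CZ^{1/3}(r\delta)^2$. This is $O(Z^{2/3})$ if $\delta\ne\delta_\ell$ or $r<Z^{-5/6}$. Summing (3.5) over the cells proves both statements. ∎

In particular, $K\le Z\log^CZ$ in a ground state.

### 3.2. States near the Fermi level

Let $U=\varphi-W$.

**Proposition 3.3.** *There are absolute constants $C_1$ and $c$ such that, for $2\le M\le Z^c$,*
$$\int_{h/M\le|x|\le Mh}U^2\,dx\le M^CZ^{1-c},\tag{3.9}$$
$$\int_{|x|\le Mh}e(x,M^{-C_1}Z)\,dx\le CZ^{2/3}/M.\tag{3.10}$$

*Proof.* In a ground state, use (3.7) for $r<r_*=Z^{-11/20}$ and (3.3) for $r\ge r_*$. By (2.10), (2.11) and (3.8),
$$\int_{r\ge r_*}\|\hat f\Psi\|^2d\mathsf m\le CZ^{3/2}.$$
Write $U=\int\alpha f\,d\mathsf m$ with $\alpha=\int f(\rho^{\rm TF}-\rho)$. By the last bound and (C), the part $r\ge r_*$ has squared $\dot H^1$ norm $O(Z^{5/3-c})$. On our shell the other part is at most $Cp^3r_*^2$. Hardy's inequality gives (3.9).

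The ball $|x|\le h/M$ contributes $O(Z^{2/3}M^{-2})$ to (3.10), by Proposition 2.2. Outside it put $|x|=he^t$ and $v=e^{t/2}u$. Up to a weight, $Z^{-4/3}(-\Delta-W)$ becomes, in angular momentum $l$,
$$\mathcal B=-h^2\partial_t^2-y(t)+\Lambda^2,\qquad y=e^{2t}w(e^t)\asymp\min(e^t,e^{-2t}),\qquad\Lambda=h(l+\tfrac12).$$
By (A), $y''-3y'=y(\frac4{3\pi}e^ty^{1/2}-2)$. After a critical point with $y''\ge0$, the function $y$ would increase forever. So its only critical point is a nondegenerate maximum.

Let $I=\{|t|\le\log M\}$ and $I'=\{|t|\le C\log M\}$. We claim that there is a subspace $\mathcal S\subset L^2(I\times S^2,\mathbb C^2)$ of dimension at most $Ch^{-2}/M$ such that
$$\operatorname{dist}(v,\mathcal S)\le M^C\bigl(h^{-1}\|\mathcal Bv\|_{I'}+h\|v\|_{I'}\bigr).\tag{3.11}$$

For $\Lambda\le c/M$ we have $y-\Lambda^2\asymp y$ on $I$. Include in $\mathcal S$ all solutions of $\mathcal Bv=0$ in these channels. Subtract the solution with the same Cauchy data at $0$. Then Gronwall's inequality for $h^2|v'|^2+(y-\Lambda^2)|v|^2$ gives (3.11).

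For $\Lambda>c/M$, include the spectral subspace $|\mathcal B|\le h/M^2$. Cut $v$ off inside $I'$, in the region where $y\le\Lambda^2/4$. The energy estimate in that region bounds the commutator by $M^Ch(\|\mathcal Bv\|_{I'}+h\|v\|_{I'})$. Again (3.11) follows.

It remains to count these last states. The eigenvalues $-\Lambda_j^2$ of $-h^2\partial_t^2-y$ with $\Lambda_j\ge c/2M$ obey the Bohr–Sommerfeld rule
$$\mathcal F(\Lambda_j)=\pi h(j+\tfrac12)+O(M^Ch^2).$$
For $\Lambda_j\ge c$ this is the single-well theorem [HR]. For small $\Lambda_j$ it follows from the Liouville–Green and Airy error bounds [O, Chapters 6 and 11]. Indeed, near either turning point the translates of $y/\Lambda_j^2$ are uniformly smooth with slope bounded away from zero, and the effective semiclassical parameter is $h/\Lambda_j$.

By (D), $\mathcal F'$ is monotone and bounded. Thus, with at most one exception, a contributing $l$ has $\mathcal F(\Lambda)/\pi h$ within $C/M$ of $\mathbb Z+\frac12$. By (D) and van der Corput's second derivative test,
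$$\Bigl|\sum_le^{2ik\mathcal F(\Lambda)/h}\Bigr|\le C(k/h)^{1/2},\qquad1\le k\le M.$$
The Erdős–Turán inequality leaves at most $C/hM$ such $l$. Each contributes $O(1/h)$ states. This proves the claim.

Apply (3.11) to an orthonormal basis of the range of $\Pi=\Pi_{M^{-C_1}Z}$, using $-\Delta-W=F+U+\mathsf X+\mu$. On the shell $I'$, the density of $\Pi$ is at most $M^CZ^{5/3}$. By (2.3), $\|1_{I'}\mathsf X\|_2\le M^CZ^{7/6}$. Together with (3.9), these bounds give
$$\|1_I\Pi\|_2^2\le\dim\mathcal S+M^C(M^{-2C_1}+Z^{-c})h^{-2}.$$
Choose $C_1$ large, and then decrease the exponent in the range of $M$. ∎

### 3.3. The pair Hamiltonian

Split $\mathcal G$ into the *long* part $\mathcal G_l=\{r\ge h/L_1\}$ and the *short* part $\mathcal G_s$. In this section put
$$\delta_f=Z/L_2\ \text{ on }\mathcal G_l,\qquad\delta_f=Z/L_1\ \text{ on }\mathcal G_s.\tag{3.12}$$
Unless stated otherwise, $\delta$, $\Pi$, $P_\pm$ and $\mathcal N$ refer to the smaller threshold. Define
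$$g_f=1(F>\delta_f)\,f\,1(F<-\delta_f),\qquad B_f=\hat g_f^*.$$
Let $\mathfrak p$ be the space of Hilbert–Schmidt operators from $\operatorname{Ran}P_-$ to $\operatorname{Ran}P_+$. On it define $\omega g=Fg-gF$. For $\mathcal A\subset\mathcal G$ define $\mathsf g:L^2(\mathcal A,\mathsf m)\to\mathfrak p$ by $\mathsf g\alpha=\int\alpha g_f\,d\mathsf m$.

On a wide cell, $\|\mathsf g\|_2^2\le CZ\varsigma$. On a regular cell,
$$\|1(\omega\le E)\mathsf g\|_{2q}^2\le C(\ell/r)^{3/q}\nu r^2\min(E,E_r),\qquad E\ge\delta_\ell,\quad1\le q\le\infty.\tag{3.13}$$
For $q=1$ this is (2.10), which also settles the case $r\asymp\ell$. For $q=\infty$, apply Propositions 2.1–2.3 to $\psi=\int\alpha f\,d\mathsf m$, noting that $\|\psi\|+r\|\nabla\psi\|\le Cr\|\alpha\|$. Then interpolate. The same proof works if the condition $\omega\le E$ is replaced by the condition that the particle or the hole has energy at most $E$.

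For $s>0$ define operators on $L^2(\mathcal A,\mathsf m)$ by
$$\chi_s(f,f')=2\operatorname{Re}\langle g_f,(\omega-is)^{-1}g_{f'}\rangle,\qquad T_s=\mathsf g^*(\omega+s)^{-1}\mathsf g.$$
The operator $\chi_s$ is accretive, and $\|\chi_s\|_q\le3\|T_s\|_q$. The norm $\|T_s\|_q$ is subadditive over cells. For accretive operators, differentiation along a segment gives
$$|\mathcal J(\chi)-\mathcal J(\chi')|\le(\|\chi\|_2+\|\chi'\|_2)\|\chi-\chi'\|_2.\tag{3.14}$$
The one-particle expression we aim at is, with $\mathcal A=\mathcal G$,
$$\mathcal E=\int_0^\infty\mathcal J(\chi_s)\,ds+\mathcal E^{\rm x},\qquad\mathcal E^{\rm x}=\frac12\int_0^\infty I(t)\,dt,\tag{3.15}$$
where $I(t)=\iint\operatorname{Tr}\bigl[(g_f^*\,e^{-t\omega}g_{f'})^2\bigr]\,d\mathsf m\,d\mathsf m'$.

For $f\in\mathcal G_l$ put $d=f-g_f-g_f^*$ and $D_f=\hat d$. Let
$$\mathcal W_{\mathcal A}=\frac12\int_{\mathcal A}(2B_f^*B_f+B_f^2+B_f^{*2})\,d\mathsf m,\qquad\mathcal Y=\int_{\mathcal G_l}\bigl(B_f^*D_f+D_fB_f+\tfrac12D_f^2\bigr)d\mathsf m.$$

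**Lemma 3.4.** *Up to a negligible error, $\mathsf H-\mathsf E^{\rm HF}\ge K+\mathcal W_{\mathcal G}+\mathcal Y$.*

*Proof.* The set $\mathcal G^c$ is covered by Proposition 3.2.

On $\mathcal G_l$ the error is $\frac12\int c(d,d)$. The operator $d$ differs from $P_+fP_++P_-fP_-$ by a term with squared Hilbert–Schmidt norm at most $2\operatorname{Tr}f\Pi$. Hence $|c(d,d)|\le C(\operatorname{Tr}f\Pi+n)$. The integral of $n$ is negligible, and (3.10) gives
$$\int_{\mathcal G_l}\operatorname{Tr}f\Pi\,d\mathsf m\le CZL_1L_2^{-c}.\tag{3.16}$$

On a short cell use (3.4) with the window $Z/L_1$. Again $\int n$ is negligible. By (3.6), (2.10) and (3.10),
$$\int\beta^2\le L_0^CL_1(r/h)^2K,\qquad\int\varpi^2\le L_0^CL_1^{-c}Z,\qquad\int\operatorname{Tr}f\Pi_{Z/L_1}\le C(h/r)L_1^{-c}Z.$$
The operators $\hat b$ and $B_f$ commute, so $\hat b^2-B_f^2=(\hat b-B_f)(\hat b+B_f)$. By (3.2), its expectation is at most $C\beta(\beta+(\operatorname{Tr}f\Pi_{Z/L_1})^{1/2})$ in modulus. Since $r\le h/L_1$, all these errors are negligible, and so is $\int B_f^*B_f$. ∎

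Call a state *admissible* if it lies in the subspace $\mathcal N\le L_2^C$ and satisfies
$$K+\int_{\mathcal G_l}\|D_f\Psi\|^2d\mathsf m\le ZL_2^C.$$
The absolute exponent $C$ may increase finitely many times below.

On each cell of $\mathcal G$ we have $\int\|B_f\Psi\|^2\le L_2^C(r/h)^2K$ and $\int\|g_f\|_2^2\le ZL_2^C(h/r)^2$. Use these and (3.2) on $\mathcal G_s$, and (3.3) on $\mathcal G_l$. The result is
$$K+\mathcal W_{\mathcal G}+\mathcal Y\ge\tfrac12K+\tfrac12\int_{\mathcal G_l}\hat f^2d\mathsf m-ZL_2^C.\tag{3.17}$$
Decompose a ground state according to $\mathcal N$. By (3.17) and (3.2), the off-diagonal terms $d_k$ of the left side are $O(ZL_2^C)$. Apply (E), with $n$ a sufficiently high power of $L_2$. By (3.17) and $\mathcal N\le K/\delta$, the resulting state is admissible. It satisfies
$$\langle K+\mathcal W_{\mathcal G}+\mathcal Y\rangle\le\mathsf E-\mathsf E^{\rm HF}+o(Z).\tag{3.18}$$

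### 3.4. Removing the small scales

Let $\mathcal G'=\mathcal G\cap\{r\ge h/L_3\}$ and $\mathcal G''=\mathcal G\setminus\mathcal G'$. We write $\varepsilon$ for quantities of size $O(L_2^CL_3^{-1/2})$.

For a vector $\Phi$ with two particles and two holes, let $A^*(\Phi)$ be the quartic creation operator with $A^*(\Phi)\Omega=\Phi$. Put
$$\Phi_{\mathcal A}=\tfrac12\int_{\mathcal A}B_f^{*2}\Omega\,d\mathsf m,\qquad\Theta=K^{-1}\Phi_{\mathcal G''},\qquad S=A^*(\Theta)-A(\Theta),$$
$$\mathcal E''=\|K^{-1/2}\Phi_{\mathcal G}\|^2-\|K^{-1/2}\Phi_{\mathcal G'}\|^2.$$
The next lemma is a first-order Schrieffer–Wolff transformation [SW].

**Lemma 3.5.** *If $\Psi$ is admissible, so are the normalized vectors $\Psi_\pm$ proportional to $(1\pm S)\Psi$. Up to errors $O(\varepsilon Z)$, the expectation of $\mathcal Y$ is unchanged and*
$$\langle K+\mathcal W_{\mathcal G'}\rangle_{\Psi_+}=\langle K+\mathcal W_{\mathcal G}\rangle_\Psi+\mathcal E'',\qquad\langle K+\mathcal W_{\mathcal G}\rangle_{\Psi_-}=\langle K+\mathcal W_{\mathcal G'}\rangle_\Psi-\mathcal E''.$$

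*Proof.* We have $\|1(K\le E)\Phi_{\mathcal A}\|\le C\|1(\omega\le E)\mathsf g\|_4^2$. Summing (3.13) over dyadic $E\ge\delta$ and over cells gives
$$\|K^{-1/2}\Phi_{\mathcal A}\|^2+\|\mathsf g\|^2\le ZL_2^C,\qquad\|\Theta\|\le\varepsilon,\qquad\|\mathsf g|_{\mathcal G''}\|^2\le\varepsilon Z.$$

Regard the tensor $\int g_f\otimes g_f\,d\mathsf m$ as an operator from any proper nonempty subset of its four indices to the others. Its norm is at most $ZL_2^C$. Indeed, Cauchy–Schwarz bounds it by $\|\mathsf g\|^2$, by $\|\int(g_f^*g_f+g_fg_f^*)\,d\mathsf m\|\le CZ^{5/6}$, or by their geometric mean.

On $\mathcal N\le L_2^C$, the operator $A(\Phi)$ is a partial scalar product times a factor at most $L_2^C$. Therefore
$$\|A(\Phi)\Psi\|\le L_2^C\|K^{-1/2}\Phi\|\|K^{1/2}\Psi\|,\qquad\|K^{1/2}A(\Theta)\Psi\|\le\varepsilon\|K^{1/2}\Psi\|,\tag{3.19}$$
and $\|S\Psi\|\le\varepsilon$. Now normal order $A(\Phi_{\mathcal A})A^*(\Theta)$. The tensor bound controls the partial contractions, and (3.19) controls the uncontracted term. Thus
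$$\langle A(\Phi_{\mathcal A})A^*(\Theta)\rangle_\Psi=\langle\Phi_{\mathcal A},\Theta\rangle+O(\varepsilon Z).$$
Since $[K,A^*(\Theta)]=A^*(\Phi_{\mathcal G''})$, it follows that, up to $O(\varepsilon Z)$,
$$\langle K\rangle_{\Psi_\pm}=\langle K\rangle_\Psi\pm2\operatorname{Re}\langle A(\Phi_{\mathcal G''})\rangle_\Psi+\langle\Phi_{\mathcal G''},\Theta\rangle,$$
$$\langle A(\Phi_{\mathcal A})\rangle_{\Psi_\pm}=\langle A(\Phi_{\mathcal A})\rangle_\Psi\pm\langle\Phi_{\mathcal A},\Theta\rangle.$$

We also have $\int B_f^*B_f\,d\mathsf m\le\|\mathsf g\|^2\mathcal N^2$. So this term changes by $O(\varepsilon Z)$, and its part over $\mathcal G''$ is $O(\varepsilon Z)$.

Finally, $\widehat{\Pi f\Pi}$ commutes with $S$ and $\mathcal N$. On our subspace, the squared norm of the rest of $D_f$ integrates to at most $ZL_2^C$. Hence $\mathcal Y$ changes by $O(\varepsilon Z)$. Adding the terms proves the lemma. ∎

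### 3.5. Exchanging pairs for bosons

Outside the window, round $|F|$ down to the grid $\delta(1+1/L_3)^j$. Inside it, replace $|F|$ by $0$. This defines $\tilde K\le K$ and $\tilde\omega$. It splits $\mathfrak p$ into blocks with fixed rounded particle and hole energies.

On $\mathcal G'$ we have $\|\mathsf g\|_2^2\le ZL_3^3$. By (2.9), all but $L_3^3$ blocks together contribute at most $1$ to this number. In each of those $L_3^3$ blocks, keep the eigenvectors of the compression of $\mathsf g\mathsf g^*$ with eigenvalue at least $ZL_3^{-10}$. We get orthonormal vectors $e_1,\dots,e_m\in\mathfrak p$, with orthogonal projection $\mathsf P$, such that
$$m\le L_3^{13},\qquad\|(1-\mathsf P)\mathsf g\|^2\le2ZL_3^{-7},\qquad\|e_j\|_{\rm op}^2\le CZ^{-2/3}L_3^{11}.\tag{3.20}$$
The last bound holds because $\|\mathsf g\alpha\|_{\rm op}^2\le C(L_3/h)\|\alpha\|^2$. Since $\|(1-\mathsf P)\mathsf g\|\,\|\mathsf g\|_2\le2ZL_3^{-2}$, replacing $g_f$ by $\mathsf Pg_f$ in $B_f$ changes $\mathcal W_{\mathcal G'}$ and $\mathcal Y$ by $O(\varepsilon Z)$ in admissible states.

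Let $c_j^*=\hat e_j$. Adjoin $m$ true bosonic modes $\mathsf a_j$, with vacuum $\Omega_B$ and energy $K_B=\sum\tilde\omega_j\mathsf a_j^*\mathsf a_j$. We exchange the two families by the beam-splitter unitary familiar from quantum optics:
$$\mathcal U=e^{\pi G/2},\qquad G=\sum_j(\mathsf a_j^*c_j-c_j^*\mathsf a_j).$$
It commutes exactly with $\tilde K+K_B$ and with $\mathcal N+2\sum\mathsf a_j^*\mathsf a_j$.

Restrict the last operator to values at most $L_2^C$. Then $[\mathsf a_j,G]=c_j$. By (3.20), $[c_j,c_k^*]=\delta_{jk}+O(Z^{-2/3}L_3^C)$, so $[c_j,G]=-\mathsf a_j+O(Z^{-2/3}L_3^C)$.

The operator $[d,e_j]$ has bounded Hilbert–Schmidt norm, no $\Pi\Pi$ block, and zero trace against $P$. So (3.2) gives $[D_f,G]=O(L_3^C)$. By Duhamel's formula,
$$\mathcal U^*\mathsf a_j\mathcal U=c_j+O(Z^{-2/3}L_3^C),\qquad\mathcal U^*D_f\mathcal U=D_f+O(L_3^C).\tag{3.21}$$
Both errors cost $O(\varepsilon Z)$ in the energy, since $\mathsf m(\mathcal G_l)\le Z^{1/3}L_2^C$.

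Let $\mathsf x_f=\mathsf a(\mathsf Pg_f)+\mathsf a^*(\mathsf Pg_f)$, and let $E_B$ be the ground state energy of
$$H_B=K_B+\tfrac12\int_{\mathcal G'}(\mathsf x_f^2-\|\mathsf Pg_f\|_2^2)\,d\mathsf m.$$

**Lemma 3.6.** *In an admissible state, $\langle K+\mathcal W_{\mathcal G'}+\mathcal Y\rangle\ge E_B-o(Z)$.*

*Proof.* Put $D_f=0$ on $\mathcal G_s$, and pass to the vector $\mathcal U(\Psi\otimes\Omega_B)$. Use (3.21) and drop $\tilde K\ge0$. It remains to bound $H_B$ from below with $\mathsf x_f$ replaced by $\mathsf x_f+D_f$.

Up to a constant, this operator is half the sum of the squares of a family of symmetric operators. The family consists of the operators $\mathsf x_f+D_f$ and of the oscillator coordinates and momenta, weighted by $\tilde\omega_j^{1/2}$. Its Gram operator $\Gamma$ is nonnegative, so $\operatorname{Tr}\Gamma\ge\|\operatorname{Im}\Gamma\|_1$, where the imaginary part is taken entrywise. This is a form of Robertson's uncertainty relation [R].

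If $D=0$, then $\operatorname{Im}\Gamma$ does not depend on the state. Its real normal form decouples the oscillators, so equality holds in the ground state.

The operators $D_f$ add to $\operatorname{Im}\Gamma$ only the kernel $\langle[D_f,D_{f'}]\rangle/2i$. This is the imaginary part of the nonnegative kernel $\operatorname{Tr}\gamma d(1-\gamma)d'$, whose diagonal is at most $C(\operatorname{Tr}f\Pi+L_2^C)$. By (3.16), its trace norm is $o(Z)$. ∎

**Lemma 3.7.** *$E_B-\mathcal E''=\mathcal E+o(Z)$.*

*Proof.* Build $\tilde\chi_s$ from $\mathsf P\mathsf g$ and $\tilde\omega$ on $\mathcal G'$. Let $\lambda_j$ be the normal frequencies of $H_B$. Sylvester's determinant identity, applied to the linear equations of motion, gives
$$\det(1+\tilde\chi_s)=\prod_j\frac{\lambda_j^2+s^2}{\tilde\omega_j^2+s^2}.$$
Hence
$$E_B=\tfrac12\sum_j(\lambda_j-\tilde\omega_j)-\tfrac12\|\mathsf P\mathsf g\|_2^2=\int_0^\infty\mathcal J(\tilde\chi_s)\,ds.$$
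By (3.13), $\int\|T_s\|_2^2\,ds\le ZL_2^C$. By (3.20), on $\mathcal G'$,
$$\|\chi_s-\tilde\chi_s\|_2\le CL_3^{-1}\|T_s\|_2+CZL_3^{-2}/(s+\delta).$$
So by (3.14), we may remove the tilde at a cost $O(\varepsilon Z)$.

For any $\mathcal A$, Wick's theorem and Plancherel's formula give
$$\|K^{-1/2}\Phi_{\mathcal A}\|^2=\frac12\int_0^\infty\!\!\iint\langle g_f,e^{-t\omega}g_{f'}\rangle^2\,d\mathsf m\,d\mathsf m'\,dt-\mathcal E^{\rm x}_{\mathcal A}=\frac1{4\pi}\int_0^\infty\operatorname{Tr}\chi_s^2\,ds-\mathcal E^{\rm x}_{\mathcal A}.$$
Moreover,
$$|\mathcal E^{\rm x}_{\mathcal G'}|\le C\delta^{-1}\mathsf m(\mathcal G')^2\sup\|g_f\|_2^2\le Z^{1/3}L_3^C.$$
It remains to replace $\mathcal G'$ by $\mathcal G$ in $\int(\mathcal J(\chi_s)+\frac1{4\pi}\operatorname{Tr}\chi_s^2)\,ds$. The derivative of the integrand with respect to $\chi$ is $\frac1{2\pi}\chi^2(1+\chi)^{-1}$, which has trace norm at most $\|\chi\|_2^2$. By (3.13), the operator $\chi_s$ changes in norm by at most
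$$C\|\omega^{-1/2}\mathsf g\|\,\|\omega^{-1/2}\mathsf g|_{\mathcal G''}\|\le\varepsilon.$$
The cost is again $O(\varepsilon Z)$. ∎

Combining (3.18) with Lemmas 3.5–3.7, we obtain
$$\mathsf E-\mathsf E^{\rm HF}\ge\mathcal E-o(Z).\tag{3.22}$$

## 4. Upper estimate

Instead of (3.12), we now take
$$\delta_f=\delta=ZL_0^{-1/2}\quad\text{on all of }\mathcal G.\tag{4.1}$$
The proofs of Lemmas 3.5 and 3.7 and of (3.21) are unchanged.

On each cell, $\|\tilde\omega^{-1/2}\mathsf g\|\,\|\mathsf g\|_2\le Z^{1/2}L_2^C$. As in (3.17), this gives $H_B\ge\frac12K_B-ZL_2^C$. By (E), there is a unit vector $\phi$ with at most $L_2^C$ bosons, with $\langle K_B\rangle\le ZL_2^C$, and with energy $E_B+o(Z)$.

The vector $\mathcal U^*(\Omega\otimes\phi)$ defines a mixed state of $Z$ electrons. It has no particles or holes in the window, and in it
$$K\le(1+1/L_3)\langle\phi,K_B\phi\rangle.$$
So it is admissible. By (3.21), and the analogous formula $\mathcal Uc_j\mathcal U^*=\mathsf a_j+O(Z^{-2/3}L_3^C)$, it satisfies $\langle K+\mathcal W_{\mathcal G'}\rangle\le E_B+o(Z)$. Apply $1-S$ and normalize. By Lemmas 3.5 and 3.7, we get an admissible state $\Psi$, still with an unexcited window, such that
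$$\langle K+\mathcal W_{\mathcal G}\rangle\le\mathcal E+o(Z).\tag{4.2}$$
We show that the remaining terms of (3.1) have a negligible upper bound in $\Psi$.

Extend the definition of $B_f$ to all $f$, and put $a=P_+fP_++P_-fP_-$. Normal-ordered terms containing a window operator have zero expectation.

Over any set, $\int{:}\hat a^2{:}\,d\mathsf m$ is bounded by twice the sum of $|x_j-x_k|^{-1}$ over all pairs of excitations. By Hardy's inequality and Proposition 2.2(4), its expectation is $O(Z^{2/3}L_2^C)$.

On $\mathcal G$ we have $\int\|\hat a\Psi\|^2\le Z^{5/6}L_2^C$ and $\int\|B_f\Psi\|^2\le ZL_2^C$. Therefore
$$\langle\mathcal Q_{\mathcal G}-\mathcal W_{\mathcal G}\rangle=O(Z^{11/12}L_2^C).$$

The operator $\mathcal Q_{\mathcal G^c}$ changes the number of pairs by at most two. Average it over the three vectors $e^{\pi ij\mathcal N/3}\Psi$, $j=0,1,2$. Only the number-preserving part survives. Applying Proposition 3.2 to the vectors with $j=1,2$, we find, up to a negligible error,
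$$\langle\mathcal Q_{\mathcal G^c}\rangle\le3\int_{\mathcal G^c}\|B_f\Psi\|^2d\mathsf m.$$
By (3.2),
$$\|B_f\Psi\|^2\le\min\bigl(n\operatorname{Tr}fP,\ \|QfP\|_2^2K/\delta\bigr).$$
The first bound makes $\mathcal A_1$ negligible. By (2.11), the second does the same for $\mathcal A_2$ and for the wide cells, which have $\varsigma\le C/L_0$.

Regular cells with $\ell\le Ch/L_0$ or $r\le CZ^{-5/6}$ are negligible by (3.6). For regular cells with $\ell\ge chL_0$, take the geometric mean of (3.6) and the second bound. This gives
$$C(p^3\ell^3\delta^{-1}\log Z)^{1/2}K\le CK/L_0.$$

We have shown that
$$\langle\mathsf H\rangle-\mathsf E^{\rm HF}\le\mathcal E+o(Z)+CZ^{-c}K.$$
In Section 5 we show that $\mathcal E=O(Z\log Z)$. So (3.7) gives $K\le Z\log^CZ$, and therefore
$$\mathsf E-\mathsf E^{\rm HF}\le\mathcal E+o(Z).\tag{4.3}$$

## 5. Trace asymptotics

**Proposition 5.1.** *For either choice (3.12) or (4.1),*
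$$\mathcal E=-\tfrac\kappa3Z\log Z+\mathsf bZ+o(Z).$$

We begin with uniform bounds. By (3.13), on a regular cell,
$$\|T_s\|_2^2\le C\nu^2\ell^3r\log^2(1+E_r/s),\qquad s\ge\delta_\ell.\tag{5.1}$$
On a wide cell, $\|T_s\|_1\le CZ\varsigma/s$.

Put $r_s=Z^{2/3}/s$. Let $\mathcal G_M$ consist of the cells of $\mathcal G$ with $\varsigma\ge1/M$ and $1/M\le r/r_s\le M$. Sum the square roots of these bounds over the cells, using (2.1). For $s\ge Z$ this gives
$$\|T_s\|_2^2\le C\frac Zs\min\Bigl(1,\frac{Z^{4/3}}s\Bigr)^c\ \text{ on }\mathcal G,\qquad\|T_s\|_2^2\le C\frac ZsM^{-c}\ \text{ on }\mathcal G\setminus\mathcal G_M.\tag{5.2}$$
So restricting to $\mathcal G_M$ changes $\chi_s$ by $O(M^{-c}(Z/s)^{1/2})$ in Hilbert–Schmidt norm.

### 5.1. Low frequencies

We claim that
$$|\mathcal J(\chi_{Z\sigma})|\le C\sigma^{c-1},\qquad0<\sigma\le1.\tag{5.3}$$
Since $T_s\le2T_\delta$ for $s\le\delta$, the argument below need only be given for $s=Z\sigma\ge\delta$. By (5.2) we may also assume that $\sigma$ is small.

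Put $M=\sigma^{-1/4C_1}$. On each cell write $(\omega+s)^{-1/2}\mathsf g=Y_1+Y_2$, where $Y_2$ is the part with $\omega\le\min(\delta_\ell,\sigma^{1/4}Z)$.

For $\operatorname{Re}x\ge0$ we have $|\log(1+x)-x|\le C|x|^2/(1+|x|)$. The Weyl and Ky Fan inequalities therefore give
$$|\mathcal J(\chi_s)|\le C\bigl(\|Y_1\|_4^4+\|Y_2\|_{2q}^{2q}\bigr),\qquad1<q\le2.$$
Use (5.2) at $s=Z$ for the part $\omega>\sigma^{1/4}Z$, and (5.1) at $\max(s,\delta_\ell)$ for the part $\omega>\delta_\ell$. This gives
$$\|Y_1\|_4^2\le C\sigma^{-1/4}+C\log(2/\sigma).$$
On one cell, (3.13) gives $\|Y_2\|^2\le C(r/\ell)^2/\sigma$. Also $\|\Pi f\Pi\|_2\le\varpi$, so (2.10), (2.11) and (3.10) give
$$\|Y_2\|_2^2\le C\sigma^{-1}\min(\varsigma,1/\varsigma M)\le C\sigma^{-1}(\varsigma/M)^{1/3}.$$
Interpolating and summing over the cells, we get $\|Y_2\|_{2q}^{2q}\le C_q\sigma^{-q}M^{-1/3}$. Taking $q$ close to $1$ proves (5.3).

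### 5.2. Orbital frequencies

Next, for fixed $\sigma>0$,
$$\mathcal J(\chi_{Z\sigma})\to\mathcal J(\chi^{\rm cl}_\sigma).\tag{5.4}$$
Rescale $x$ by $h$. We first prove, for real $f,f'\in C_0^\infty(\mathbb R^3)$ and $\theta_1,\theta_2\in C_0^\infty(\mathbb R)$, that
$$h^2\operatorname{Tr}f\theta_1(F/Z)f'\theta_2(F/Z)\to\int\langle f,\theta_1(\tau+\mathcal L)f'\rangle\,\theta_2(\tau)\,d\tau.\tag{5.5}$$
By Proposition 2.2 we may assume that $f$ and $f'$ vanish near $0$.

Let $\eta\in C_0^\infty(\mathbb R^3\setminus0)$ equal $1$ near their supports. Let $H=-h^2\Delta-\tilde w$, where $\tilde w$ is smooth, equals $w$ near $\operatorname{supp}\eta$, equals $-1$ near infinity, and has $0$ as a regular value. Put $R=(H/h-\zeta)^{-1}$.

For $|\theta(\tau)|\le C\langle\tau\rangle^{-1}$, Proposition 2.2 shows that the density of $|\theta|^2(F/Z)$ is locally $O(h^{-2})$. So (3.9) and (2.3) give, in Hilbert–Schmidt norm,
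$$\eta\theta(F/Z)=R\eta(F/Z-\zeta)\theta(F/Z)+Rh^{-1}[H,\eta]\theta(F/Z)+o(1/h).\tag{5.6}$$

We use two standard facts about $H$ [DS, Chapters 10–11; PR], for bounded symbols $a$ with $x$-support where $\eta=1$.

* For $\zeta=iN$ with $N\ge1$, $\limsup h\|\operatorname{Op}(a)R\|_2\le C\|a\|_{L^2(\Sigma)}$.
* Suppose that $a$ has compact support and that the periodic points in $\Sigma\cap\operatorname{supp}a$ have measure zero. Then $h^2\operatorname{Tr}\operatorname{Op}(a)\theta(H/h)\to\int\theta\,d\tau\int a\,d\Sigma$ for Schwartz functions $\theta$.

Choose $a\in C_0^\infty$, supported close to $\Sigma$ and away from $x\times\xi=0$, with $|a|\le|f|$ and $\|f-a\|_{L^2(\Sigma)}\le N^{-2}$. By (5.6) with $\zeta=iN$ and the first fact,
$$\limsup h\|\operatorname{Op}(f-a)\theta_1(F/Z)\|_2\le C/N.$$

Since $|x|^2w$ tends to $0$ at both ends, trajectories from $\operatorname{supp}a$ stay in a compact subset of $\mathbb R^3\setminus0$. Choose a new $\eta$, equal to $1$ near that set, and a corresponding $H$. Egorov's theorem gives $\|\operatorname{Op}(a)Rh^{-1}[H,\eta]\|\to0$. So (5.6) with $\theta=(\tau-\zeta)^{-1}$ gives
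$$\|\operatorname{Op}(a)(\theta(F/Z)-\theta(H/h))\|_2=o(1/h).$$
The Helffer–Sjöstrand formula extends this to $\theta_1$. Treat $f'$ and $\theta_2$ in the same way, with the same $H$. Then (5.5) follows from Fourier inversion, Egorov's theorem, the second fact and (D), on letting $N\to\infty$.

Now apply (5.5) to the function $1(\tau>0>\tau')/(\tau-\tau'-i\sigma)$ of the two energies. This is justified by three bounds. The spectral measures are locally bounded by Proposition 2.2. Their mass near the axes is small by (3.10). Their total mass in this quadrant is bounded by (2.10) and (2.11).

Integration over $\tau'$ produces the factor $\omega=\tau-\tau'$. By time reversal, the spectral measure of $\mathcal L$ between $f$ and $f'$ is real and even. Hence the rescaled kernel of $\chi_{Z\sigma}$ converges to
$$\langle f,\mathcal L^2(\mathcal L^2+\sigma^2)^{-1}f'\rangle,$$
boundedly on each $\mathcal G_M$. By (5.2), it converges in Hilbert–Schmidt norm. By (2.2), the map $\alpha\mapsto\int\alpha f\,d\mathsf m$ is a co-isometry onto $\dot H^1$. So the limit has the same nonzero spectrum as $\chi_\sigma^{\rm cl}$, and (5.4) follows from (3.14).

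### 5.3. High frequencies

For $s\ge Z$ we claim that
$$\Bigl|\mathcal J(\chi_s)+\int\frac{\rho^{\rm TF}}W\,\mathsf j(s/W)\,dx\Bigr|\le C\vartheta^{1+c},\qquad\vartheta=Z/s.\tag{5.7}$$
The integral is the local version of $\frac1{4\pi}\operatorname{Tr}\chi_s^2$. It equals
$$\frac1{4\pi}\iint\Bigl(\frac{4\pi}{|q|^2}\,k\,\mathsf L(q/k,s/k^2)\Bigr)^2\frac{dq\,dx}{(2\pi)^3},\qquad k=W^{1/2}.\tag{5.8}$$
The cell bounds (3.13) hold for the homogeneous gas by direct integration. So the truncations below are also allowed in (5.8).

Take $M=\vartheta^{-c_1}$ with $0<c_1\ll\epsilon_0$. By (5.2) we may assume that $\vartheta$ is small and that $s\le MZ^{4/3}$. We may also restrict to $\mathcal G_M$, on which the constraints defining $\mathcal G$ are then automatic. There (3.13) gives $\|\chi_s\|\le M^C\vartheta^2$. So we may replace $\mathcal J(\chi_s)$ by $-\frac1{4\pi}\operatorname{Tr}\chi_s^2$.

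By (3.13) and its one-particle variant, we may further restrict both energies smoothly to $M^{-C}s\le|F|\le M^Cs$. All these changes cost $O(M^{-c}\vartheta)$.

The Helffer–Sjöstrand formula in two variables now writes $\chi_s$ as a superposition of kernels
$$s\operatorname{Tr}f(F-s\zeta)^{-1}f'(F-s\zeta')^{-1}.\tag{5.9}$$
The weights vanish to any prescribed order on the real axes. Let $N$ bound $M$, $|\zeta|$, $|\zeta'|$, $|\operatorname{Im}\zeta|^{-1}$ and $|\operatorname{Im}\zeta'|^{-1}$. It suffices to compare (5.9) with its version for the frozen operator $-\Delta-W(y)$, with Hilbert–Schmidt error $N^C\vartheta^{1/2+c}$.

Put $d=|x-y|$ and $k=W(y)^{1/2}$. Let $S(x,y)$ be the distance in the metric $W|dx|^2$. For $d\le hM^{-C}$ we have $|\nabla_xS|^2=W(x)$ and
$$|\partial_x^\alpha(S-kd)|\le M^CZd^{2-|\alpha|},\qquad|\alpha|\le2.\tag{5.10}$$
Consider the kernel
$$u_\zeta(x,y)=e^{\pm i(S-kd)}\,\frac{e^{i\sqrt{k^2+s\zeta}\,d}}{4\pi d},$$
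cut off to that region. The sign is that of $\operatorname{Im}\zeta$, and the square root has positive imaginary part. This kernel decays on a scale at most $N^Cr_s$, and $sr_s/h=Z$. Differentiating and using (5.10), we find
$$\|(-\Delta-W-s\zeta)u_\zeta-\delta_y\|\le N^CZr_s^{1/2}.$$
The terms $\mathsf Xu_\zeta$ and $\mu u_\zeta$ obey the same bound. By (3.9), so does $Uu_\zeta$ in quadratic mean over $y$. Hence
$$\|(F-s\zeta)^{-1}\delta_y-u_\zeta\|\le N^C\vartheta r_s^{1/2}\tag{5.11}$$
in quadratic mean over our shell. For every $y$, each of the two terms has norm at most $N^Cr_s^{1/2}$.

Replacing the resolvents in (5.9) by $u_\zeta$ therefore gives an error kernel of size $N^CZ^{2/3}r_s^3$ in $L^\infty$, and of size $N^C\vartheta Z^{-1/3}r_s^{-2}$ in $L^1(d\mathsf m\,d\mathsf m')$. Its squared Hilbert–Schmidt norm is at most the product of these two numbers, which is $N^C\vartheta^2$.

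In the product $u_\zeta\overline{u_{\bar\zeta'}}$ the two extra phases either cancel or add. If they cancel, the product is exactly the frozen one. If they add, there are two cases.

* For $s\ge Z^{5/4}$, the extra phase is $O(N^CZ^{-1/6})$ on the decay scale, by (5.10).
* For $s\le Z^{5/4}$, this product and the frozen one carry the phases $\pm2S$ and $\pm2kd$. Their gradients exceed $N^{-C}Z^{1/12}/r_s$. Remove the set $d\le Z^{-1/24}r_s$ and integrate by parts against $f$. Both products gain a factor $N^CZ^{-c}$ in $L^1(d\mathsf m\,d\mathsf m')$.

Finally, $k$ varies by a relative amount $N^C\vartheta$ on the decay scale. The boundary layer of our shell has the same relative volume. So Plancherel's formula identifies the frozen trace with the truncated form of (5.8), up to $M^C\vartheta^{1+c}$. The total error is $C\vartheta(M^{-c}+M^C\vartheta^c)$. This proves (5.7) when $c_1$ is small.

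### 5.4. The exchange term

Let $V_t=\int e^{-t\omega/2}g_f\otimes e^{-t\omega/2}g_f\,d\mathsf m$. Then $I(t)$ is the expectation in $V_t$ of the unitary that exchanges the two particles. For $s=1/t$ we have $\|V_t\|\le s\|T_s\|_2$. So for $t\le1/Z$, the bounds (5.2) control $tI(t)/Z$, and restricting to $\mathcal G_M$ changes it by $O(M^{-c})$.

Let $G^\pm$ be $e^{-t|F|}$ restricted to the particle or hole energies in question. Then
$$|\operatorname{Tr}(fG^+f'G^-)^2|\le\|f^{1/2}G^+f'^{1/2}\|_2\,\|f'^{1/2}G^-f^{1/2}\|_2.$$
For $Z\le s\le Z^{4/3}$, Proposition 2.2 bounds the integral of this over $\mathcal G_M\times\mathcal G_M$ by $M^Cr_s^{-2}Z^{-1/3}s$. Optimizing in $M$ gives
$$t|I(t)|\le CZ\min(u,1/u)^c,\qquad u=Z^{4/3}t,\quad t\le1/Z,\tag{5.12}$$
with an absolute $c$. For $t\ge1/Z$, the estimates used at $t=1/Z$ hold with an extra factor $Ce^{-\delta t}$. These times contribute $O(Z^{1-c}L_2)=o(Z)$.

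Now fix $u$ and $M$. By (5.10), (5.11) and the same energy truncation, $G^\pm$ agree with their frozen kernels up to a relative error $o(1)$ in $L^2(dx\,dy)$ over the shell. On this scale, all the localized factors $f^{1/2}G^\pm f'^{1/2}$ have bounded Hilbert–Schmidt norm. We may therefore replace them by the frozen ones, one at a time.

It follows that $tI(t)/Z$ converges to its value for the homogeneous gas, integrated over $x$. By (5.12), dominated convergence and (F),
$$\mathcal E^{\rm x}=\kappa_{\rm x}\int\rho^{\rm TF}dx+o(Z)=\kappa_{\rm x}Z+o(Z).\tag{5.13}$$

### 5.5. End of the proof

For small $q$ and $u$, the Lindhard function has the classical form
$$\mathsf L(q,u)\sim\frac1{2\pi^2}R\Bigl(\frac u{2|q|}\Bigr),\qquad R(x)=1-x\arctan\frac1x,\qquad\int_0^\infty R^2dx=\frac\pi3(1-\log2),$$
with a power remainder. Hence $u\mathsf j(u)=\kappa+O(u^c)$ at $0$. At infinity, $u\mathsf j(u)=O(u^{-c})$.

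Put $s=Z\sigma$ in (5.7) and let $Z\to\infty$. By (5.4),
$$\mathcal J(\chi_\sigma^{\rm cl})=-\kappa/\sigma+O(\sigma^{-1-c}),\qquad\sigma\ge1.$$
Together with (5.3), this shows that the integrals in (1.5) converge absolutely. By (5.3), (5.4), (5.7) and dominated convergence,
$$\begin{aligned}\int_0^\infty\mathcal J(\chi_s)\,ds={}&Z\int_0^\infty\Bigl(\mathcal J(\chi_\sigma^{\rm cl})+\frac\kappa\sigma1_{\sigma>1}\Bigr)d\sigma\\&-\int\rho^{\rm TF}\int_{Z/W}^\infty\mathsf j(u)\,du\,dx+o(Z).\end{aligned}$$
Since $Z/W=h/w$, the inner integral equals
$$\frac\kappa3\log Z+\kappa\log w+\int_0^\infty\Bigl(\mathsf j(u)-\frac\kappa u1_{u<1}\Bigr)du+o(1).$$
The error is dominated by $C(1+|\log w|)$. Adding (5.13) proves Proposition 5.1. With (3.22) and (4.3), this proves Theorem 1.1. ∎

## 6. Miscellaneous

*Proof of Corollary 1.2.* Dilations preserve both the set of all states and the set of Slater determinants. Stationarity under dilations shows that the kinetic energies of the two minimizers are $-\mathsf E$ and $-\mathsf E^{\rm HF}$. Now apply (1.4). ∎

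**Remark 6.1.** In hartrees, $A=\frac23\kappa\approx0.02073$ and $B=2\mathsf b$. I have not evaluated the first integral in (1.5) numerically, so I make no claim about agreement with the extrapolated value in [BCGP].

**Problem 6.2.**

(i) Evaluate (1.5), using action-angle variables for the Thomas–Fermi flow.

(ii) Replace $o(Z)$ in (1.4) by $O(Z^{1-c})$.

(iii) Extend (1.4) to molecules whose nuclei are at distances of order $Z^{-1/3}$. This would require analogues of (B) and (3.10) without spherical symmetry.

## Bibliography

[Ba] V. Bach, *Error bound for the Hartree–Fock energy of atoms and molecules*, Commun. Math. Phys. 147, 527–548 (1992).

[BCGP] K. Burke, A. Cancio, T. Gould, S. Pittalis, *Locality of correlation in density functional theory*, arXiv:1602.08546.

[BLPS] N. Benedikter, S. Lill, M. Porta, B. Schlein, *Upper bound on the correlation energy of a dense Fermi gas in the thermodynamic limit*, arXiv:2610.25262.

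[BNPSS] N. Benedikter, P. T. Nam, M. Porta, B. Schlein, R. Seiringer, *Correlation energy of a weakly interacting Fermi gas*, Invent. Math. 225, 885–979 (2021).

[CHN] M. R. Christiansen, C. Hainzl, P. T. Nam, *The correlation energy of the electron gas in the mean-field regime*, arXiv:2405.01386.

[DS] M. Dimassi, J. Sjöstrand, *Spectral Asymptotics in the Semi-Classical Limit*, Cambridge University Press, 1999.

[FL] C. Fefferman, R. de la Llave, *Relativistic stability of matter I*, Rev. Mat. Iberoam. 2, 119–213 (1986).

[FS1] C. Fefferman, L. A. Seco, *On the energy of a large atom*, Bull. AMS 23, 525–530 (1990).

[FS2] C. Fefferman, L. A. Seco, *Aperiodicity of the Hamiltonian flow in the Thomas–Fermi potential*, Rev. Mat. Iberoam. 9, 409–551 (1993).

[GB] M. Gell-Mann, K. A. Brueckner, *Correlation energy of an electron gas at high density*, Phys. Rev. 106, 364–368 (1957).

[GS] G. M. Graf, J. P. Solovej, *A correlation estimate with applications to quantum systems with Coulomb interactions*, Rev. Math. Phys. 6, 977–997 (1994).

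[HPR] C. Hainzl, M. Porta, F. Rexze, *On the correlation energy of interacting fermionic systems in the mean-field regime*, Commun. Math. Phys. 374, 485–524 (2020).

[HR] B. Helffer, D. Robert, *Puits de potentiel généralisés et asymptotique semi-classique*, Ann. Inst. H. Poincaré Phys. Théor. 41, 291–331 (1984).

[I1] V. Ivrii, *Asymptotics of the ground state energy for atoms and molecules in the self-generated magnetic field*, arXiv preprint, December 2011.

[I2] V. Ivrii, *Asymptotics of the ground state energy of heavy molecules and related topics*, arXiv:1210.1132. Also Chapter 25 of *Microlocal Analysis, Sharp Spectral Asymptotics and Applications V*, Springer, 2019.

[KR] H. Kunz, R. Rueedi, *Atoms and quantum dots with a large number of electrons: the ground-state energy*, Phys. Rev. A 81, 032122 (2010).

[L] E. H. Lieb, *Thomas–Fermi and related theories of atoms and molecules*, Rev. Mod. Phys. 53, 603–641 (1981).

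[LS] E. H. Lieb, J. P. Solovej, *Ground state energy of the one-component charged Bose gas*, Commun. Math. Phys. 217, 127–163 (2001).

[O] F. W. J. Olver, *Asymptotics and Special Functions*, Academic Press, 1974.

[OMS] L. Onsager, L. Mittag, M. J. Stephen, *Integrals in the theory of electron correlations*, Ann. Physik 473, 71–77 (1966).

[PR] V. Petkov, D. Robert, *Asymptotique semi-classique du spectre d'hamiltoniens quantiques et trajectoires classiques périodiques*, Comm. PDE 10, 365–390 (1985).

[PV] B. Perthame, L. Vega, *Morrey–Campanato estimates for Helmholtz equations*, J. Funct. Anal. 164, 340–355 (1999).

[R] H. P. Robertson, *An indeterminacy relation for several observables and its classical interpretation*, Phys. Rev. 46, 794–801 (1934).

[Sa] K. Sawada, *Correlation energy of an electron gas at high density*, Phys. Rev. 106, 372–383 (1957).

[So] J. P. Solovej, *The ionization conjecture in Hartree–Fock theory*, Ann. of Math. 158, 509–576 (2003).

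[SW] J. R. Schrieffer, P. A. Wolff, *Relation between the Anderson and Kondo Hamiltonians*, Phys. Rev. 149, 491–492 (1966).
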